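\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
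\title{Diameter bounds for primitive coherent configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every constituent graph of a primitive coherent configuration on $n$ points has diameter at most $\exp(C(\log n)^{4/5})$, unless the configuration consists of the orbitals of an affine group over a prime field. The same alternative holds for the inverse spectral gap. We make no assumption on rank, valencies, commutativity or automorphisms. The constant is effective, and the classification of finite simple groups is not used.
\end{abstract}

\section{Introduction}

A recurring theme in geometry and group theory is that a homogeneous space of very large diameter has to be close to an abelian one. Gromov's theorem on polynomial growth is the model for this. For finite groups, Breuillard and Tointon \cite{BT} showed, without the classification of finite simple groups, that the connected Cayley graphs of a non-abelian simple group $G$ have diameter $O_\eps(|G|^\eps)$ for every $\eps>0$.

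Coherent configurations keep the numerical regularity of a permutation group and discard the group. Since the work of Babai \cite{Babai}, it has been a standing question which properties of primitive groups survive this step. Let us summarize what is known about diameters. Liebeck, Macpherson and Tent \cite{LMT} described the families of primitive groups whose orbital graphs have bounded diameter. Upper bounds for affine groups were obtained in \cite{MS,Skr}. Pyber and Skresanov \cite{PS} bounded the edge expansion of a constituent graph in terms of its diameter, and applied this to automorphisms of distance-regular graphs. Logarithmic bounds are known in two important special cases, which we recall.

\begin{theorem}[\cite{Pyber,LS}]\label{thm:known}\leavevmode
\begin{enumerate}
\item A distance-regular graph with $n$ vertices and valency at least three has diameter at most $5\log_2 n$.
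\item The Cayley graph of a non-abelian finite simple group $G$ with respect to a non-trivial conjugacy class $S$ has diameter $O(\log|G|/\log|S|)$.
\end{enumerate}
\end{theorem}

The first statement depends on the three-term recurrence of a distance-regular graph, and the second on the classification. Neither tool is available in general. Mar\'oti and Skresanov \cite{MS} point to the problem of proving $n^{o(1)}$ bounds for orbital diameters of primitive groups of degree $n$ and, more generally, of bounding the diameters of the constituent graphs of primitive coherent configurations.

In this article, we treat arbitrary primitive coherent configurations and obtain a power saving in the exponent: the diameter is at most $\exp(C(\log n)^{4/5})$, and the only exceptions come from affine groups. The idea is to choose the constituent with the smallest spectral gap. Its first eigenspace embeds the configuration into a large sphere so that the edges are closest pairs. A gradient estimate for the random walk shows that this embedding is locally almost $(\log n)^{1/5}$-dimensional. This allows us to find one point whose colors distinguish all points of a large ball, and such a point produces local symmetries. Among them we find commuting ones, which we then extend to global translations.

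Several ingredients are adapted from earlier work. Eigenspace embeddings were used for diameter bounds by Godsil \cite{Godsil}. Bounding gradients by entropy increments goes back to \cite{EK,BDKY}; see also \cite{Ozawa}. Comparing determinants of quadratic forms at different scales is the method of Colding--Minicozzi \cite{CM} and Kleiner \cite{Kleiner}, made finitary by Shalom and Tao \cite{ST}. The stabilization of local symmetry groups is taken from the local theory of crystals \cite{DDSG}, and the contraction of commutators from the classical proofs of the theorems of Jordan and Bieberbach \cite{Buser}.

\section{Setting and main result}

Let $V$ be a set of $n\geq 3$ points. Logarithms are natural unless a base is shown.

\begin{definition}
A \emph{homogeneous coherent configuration} $\fX$ is a partition of $V\times V$ into \emph{basis relations} with the following properties. We write $\col(x,y)$ for the relation containing $(x,y)$ and call it the \emph{color} of the pair.
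\begin{enumerate}[(i)]
\item The diagonal is a basis relation, and so is the transpose of every basis relation.
\item For all basis relations $S_1,S_2$, the number of $z$ with $(x,z)\in S_1$ and $(z,y)\in S_2$ depends only on $\col(x,y)$.
\end{enumerate}
For a non-diagonal basis relation $S$, the \emph{constituent graph} $G_S$ has edge set $S\cup S^{\mathsf T}$. The configuration is \emph{primitive} if all constituent graphs are connected.
\end{definition}

Property (ii) is called coherence. It says that the space $\cA$ of matrices whose entries depend only on the color is an algebra. Consequently, each $G_S$ is regular, its graph distance depends only on the color, and its balls of a given radius all have the same size. Let $P_S\in\cA$ be the transition matrix of the lazy random walk on $G_S$, which stays put with probability $1/2$. Its second largest eigenvalue is denoted by $1-\lambda(S)$.

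\begin{example}\label{ex:affine}
The orbits of a primitive permutation group on pairs, called \emph{orbitals}, form a primitive coherent configuration. Take $\FF_p^d\rtimes H$, where $p$ is an odd prime and $H$ is the group of signed permutation matrices. One constituent graph is then the discrete torus, of diameter $d(p-1)/2$. So affine groups have to be excluded from any $n^{o(1)}$ bound.
\end{example}

From now on, $\fX$ is primitive. The first two parts of the next proposition are standard; for (i), compare \cite{CFM}.

\begin{proposition}\label{prop:embedding}
Let $P\in\cA$ be symmetric and stochastic, with $P\neq I$ and $P(x,x)\geq1/2$. Let $1-\lambda$ be its second largest eigenvalue.
\begin{enumerate}[(i)]
\item The graph of $P$ has diameter at most $3\lambda^{-1/2}\log(2n)$.
\item There are unit vectors $\phi_x\in\RR^V$ with $\sum_x\phi_x=0$ such that $\ip{\phi_x}{\phi_y}$ depends only on $\col(x,y)$, and
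\[
\sum_yP(x,y)\phi_y=(1-\lambda)\phi_x,\qquad |\phi_x-\phi_y|\geq 1/n\quad(x\neq y).
\]
\item If $P=P_S$, where $S$ minimizes $\lambda(S)$, then $|\phi_x-\phi_y|^2\geq4\lambda$ for all $x\neq y$, with equality on the edges of $G_S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Primitivity gives $\lambda>0$. The spectrum of $P$ is non-negative and $\tr P>1$, so $\lambda<1$. Let $q(s)=T_j(s/(1-\lambda))$, where $T_j$ is the Chebyshev polynomial. Then $|q|\leq1$ on $[0,1-\lambda]$ and $q(1)\geq\frac12(1+\sqrt{2\lambda})^j$. All entries of $q(P)$ are at least $q(1)/n-1$, which is positive if $j>2\lambda^{-1/2}\log(2n)$. This proves (i).

The projection onto the $(1-\lambda)$-eigenspace lies in $\cA$. Let $\phi_x$ be its normalized columns. As they sum to zero, two of them have distance at least $1$. In every constituent graph, these two points are joined by fewer than $n$ edges, all of the same length. This proves (ii).

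Let $l$ be the common value of $|\phi_x-\phi_y|$ on a non-diagonal relation $S'$. Then
\[
\frac{l^2}2=\frac1n\sum_{x,y}P_{S'}(x,y)|\phi_x-\phi_y|^2\geq2\lambda(S')\geq2\lambda,
\]
with equality throughout for $S'=S$. This proves (iii).
\end{proof}

Our main result reads as follows.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_*$ with the following property. Let $\fX$ be a primitive coherent configuration on $n$ points. Suppose that some non-diagonal basis relation $S$ satisfies
\[
\diam(G_S)>\exp\big(C_*(\log n)^{4/5}\big)\quad\text{or}\quad\lambda(S)^{-1}>\exp\big(C_*(\log n)^{4/5}\big).
\]
Then $V$ can be identified with a vector space $\FF_p^d$ so that the basis relations are the orbitals of $\FF_p^d\rtimes H$, for an irreducible subgroup $H\leq\GL_d(p)$. Moreover, $\Aut(\fX)=\FF_p^d\rtimes H$.
\end{theorem}

\begin{remark}
We do not claim that the exponent $4/5$ is optimal. The Johnson schemes give non-affine examples with diameter of order $\log n$, and we do not know whether a polylogarithmic bound holds in general.
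\end{remark}

We fix the notation for the proof. Let $S$ minimize $\lambda(S)$, and put $P=P_S$ and $\lambda=\lambda(S)$. Edges and balls $B_r(x)$ refer to $G_S$. With $\rho=1/(2\sqrt\lambda)$ and $u_x=\rho\phi_x$, we have
\begin{equation}\label{eq:sep}
|u_x-u_y|\geq1\quad\text{for all }x\neq y,\qquad |u_x-u_y|=1\quad\text{on edges}.
\end{equation}
If $xy$ is an edge, we call $u_y-u_x$ an \emph{edge vector}. Put
\[
N=\lceil(\log n)^{1/5}\rceil,\qquad L=\lceil\exp(\kappa N^2)\rceil,\qquad\eps=L^{-10}.
\]
By Proposition~\ref{prop:embedding}(i), either hypothesis of Theorem~\ref{thm:main} allows us to assume
\begin{equation}\label{eq:rho}
\rho\geq\exp(C_0N^4).
\end{equation}
Here $\kappa$ is a large absolute constant, $C_0$ is large in terms of $\kappa$, and $n$ is large in terms of both. The last assumption is harmless, since increasing $C_*$ makes the theorem vacuous for bounded $n$. The letters $C,c$ stand for positive absolute constants which do not depend on $\kappa$ or $C_0$.

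\section{Entropy and gradient estimates}

Let $(X_j)$ be the random walk with transition matrix $P$, and put $v_j=u_{X_{j+1}}-u_{X_j}$. For integers $t\geq1$, consider the positive semidefinite operators
\[
\Sigma_{t,x}=\frac1t\sum_{j=0}^{t-1}\EE_x[v_j\otimes v_j],
\]
which have trace $1/2$. The conditional mean of $v_j$ has norm $\lambda\rho=1/(4\rho)$. Hence, for a unit vector $\xi$ and $t\leq\rho$, the variable $\ip\xi{u_{X_t}-u_{X_0}}$ differs by at most $1/4$ from a martingale $M_t$ with increments bounded by $2$. By orthogonality of increments and Burkholder's inequality,
\begin{equation}\label{eq:mart}
t\ip{\Sigma_{t,x}\xi}\xi-\frac{t}{16\rho^2}\leq\EE_xM_t^2\leq t\ip{\Sigma_{t,x}\xi}\xi,\qquad\EE_xM_t^4\leq Ct^2.
\end{equation}

The entropy $h(t)$ of $P^t(x,\cdot)$ does not depend on $x$. Its increments $\delta(t)=h(t+1)-h(t)$ are non-negative and sum to at most $\log n\leq N^5$. Call an integer $1\leq t\leq\rho$ \emph{good} if $t\delta(t)\leq N/C_1$. The absolute constant $C_1\geq1$ is chosen in the next proof.

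\begin{proposition}\label{prop:gradient}
Let $t$ be good, $o\in V$, and $s\geq1$ an integer.
\begin{enumerate}[(i)]
\item If $t\geq16Ns^2\eps^{-2}$, then $\ip{(\Sigma_{t,o}+\eps)^{-1}v}v\leq N/10$ for every edge vector $v$ of $B_s(o)$.
\item If $t\geq16Ns\eps^{-2}$, then $\tr\big((\Sigma_{t,o}+\eps)^{-1}\Sigma_{s,o}\big)\leq N/10$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $q_x=\sqrt{P^t(x,\cdot)}\in\ell^2(V)$. The increment $\delta(t)$ is the average, over $y$ distributed as $P(x,\cdot)$, of the relative entropy of $P^t(y,\cdot)$ with respect to $P^{t+1}(x,\cdot)$. Relative entropy dominates the squared $\ell^2$-distance of the square roots. Moreover, $P(x,x)=1/2$, and $\|q_x-q_y\|$ has the same value on all edges by coherence. The triangle inequality therefore gives
\begin{equation}\label{eq:hell}
\|q_x-q_y\|^2\leq4\delta(t)\quad\text{on edges}.
\end{equation}

Let $v=u_y-u_x$ be an edge vector, $\xi$ a unit vector, and $F(w)=\ip\xi{u_w-u_o}$. Since $(1-\lambda)^t\geq1/2$,
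\[
\tfrac12|\ip\xi v|\leq\Big|\sum_w(q_y^2-q_x^2)(w)F(w)\Big|\leq2\sqrt{\delta(t)}\,\big(\|q_xF\|+\|q_yF\|\big).
\]
From \eqref{eq:mart} and Cauchy--Schwarz, we obtain $\|q_oF\|^2\leq2t\ip{\Sigma_{t,o}\xi}\xi+1$ and
\[
\|(q_x-q_o)F\|^2\leq\|q_x-q_o\|\Big(\sum_w(q_x^2+q_o^2)F^4\Big)^{1/2}\leq C\|q_x-q_o\|\big(t+|u_x-u_o|^2\big).
\]
Put
\[
e(x)=\|q_x-q_o\|+\frac{|u_x-u_o|^2}t+\sqrt{\frac Nt}.
\]
As $\|q_x-q_o\|\leq\sqrt2$ and $e(y)\leq Ce(x)$, we arrive at
\[
\ip\xi v^2\leq Ct\delta(t)\big(\ip{\Sigma_{t,o}\xi}\xi+e(x)\big).
\]
We choose $C_1$ so that $Ct\delta(t)\leq N/20$. Since $\xi$ was arbitrary, it follows that
\begin{equation}\label{eq:edge}
\ip{(\Sigma_{t,o}+\eps)^{-1}v}v\leq\frac N{20}\Big(1+\frac{e(x)}\eps\Big).
\end{equation}
In case (i), \eqref{eq:hell} gives $e(x)\leq4s\sqrt{N/t}\leq\eps$ on $B_s(o)$, which proves the claim.

For (ii), note that $I-P^j\leq j(I-P)$. So the stationary walk satisfies
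\[
\EE\|\Psi(X_j)-\Psi(X_0)\|^2\leq j\,\EE\|\Psi(X_1)-\Psi(X_0)\|^2
\]
for every Hilbert space valued map $\Psi$; compare \cite{Ball}. For $\Psi=q$ and $\Psi=u$, the distances depend only on the color, so both sides are unchanged if the walk starts at $o$. Hence $\EE_oe(X_j)\leq3\sqrt{sN/t}\leq\eps$ for $j<s$. Averaging \eqref{eq:edge} over the first $s$ steps proves (ii).
\end{proof}

\begin{remark}\label{rem:good}
Good times are plentiful. Suppose that $E\geq2$ and $m(1+\log E)\leq\frac1{10}\log\rho$. Then each of the intervals $[\rho^{1/8},\rho^{1/4}]$ and $[\rho^{1/2},\rho]$ contains $m$ good times whose successive ratios are at least $E$. To see this, choose them greedily and give $t$ the weight $1/t$. The times that are not good have total weight at most $C_1N^4$. Each choice excludes further weight at most $1+\log E$. Each interval has weight at least $\frac18\log\rho-1$, so \eqref{eq:rho} yields the claim.
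\end{remark}

We now show that the embedding is locally of low dimension.

\begin{theorem}\label{thm:dim}
For every $o\in V$, the following hold.
\begin{enumerate}[(i)]
\item There is a subspace $W$ with $\dim W\leq N$ such that all edge vectors of $B_L(o)$ lie within distance $L^{-4}$ of $W$.
\item For all $s\leq\rho^{1/4}$, we have $\det(I+\Sigma_{s,o}/\eps)\leq\eps^{-2N}$.
\end{enumerate}
\end{theorem}

\begin{proof}
For a positive semidefinite $A$ with eigenvalues $\sigma_1(A)\geq\sigma_2(A)\geq\dots$, put $\Delta(A)=\prod_{i\leq N}(\sigma_i(A)+\eps)$. We claim that, for positive semidefinite $A,B$,
\begin{equation}\label{eq:growth}
\tr\big((B+\eps)^{-1}A\big)\leq N/10\ \text{ and }\ \sigma_N(A)\geq\eps\quad\Longrightarrow\quad\Delta(B)\geq5^N\Delta(A).
\end{equation}
Let $A',B'$ be the compressions of $A,B$ to the span of the top $N$ eigenvectors of $A$. The compression of an inverse dominates the inverse of the compression, so $\tr((B'+\eps)^{-1}A')\leq N/10$. By the inequality of arithmetic and geometric means and by interlacing,
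\[
2^{-N}\Delta(A)\leq\det A'\leq10^{-N}\det(B'+\eps)\leq10^{-N}\Delta(B).
\]
This proves \eqref{eq:growth}.

Let $m=\lceil10\log L\rceil$. By Remark~\ref{rem:good}, there are good times $t_0<\dots<t_m$ in $[\rho^{1/2},\rho]$ with successive ratios at least $L^{21}\geq16N\eps^{-2}$. We have $\eps^N\leq\Delta(\Sigma_{t_i,o})\leq1$ and $5^m>1/\eps$. So Proposition~\ref{prop:gradient}(ii) and \eqref{eq:growth} show that $\sigma_N(\Sigma_{t_i,o})<\eps$ for some $i$. Let $W$ be the span of the top $N$ eigenvectors of this operator. On $W^\perp$, we have $(\Sigma_{t_i,o}+\eps)^{-1}\geq1/(2\eps)$.

By Proposition~\ref{prop:gradient}(i), the edge vectors of $B_L(o)$ lie within $\sqrt{N\eps}\leq L^{-4}$ of $W$. By Proposition~\ref{prop:gradient}(ii), the compression of $\Sigma_{s,o}$ to $W^\perp$ has trace at most $N\eps$. Fischer's determinant inequality now gives $\det(I+\Sigma_{s,o}/\eps)\leq(1+1/\eps)^Ne^N\leq\eps^{-2N}$.
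\end{proof}

For $y\in B_L(o)$, let $\bar y$ be the orthogonal projection of $u_y-u_o$ to $W$. Then
\begin{equation}\label{eq:proj}
|\bar y-(u_y-u_o)|\leq L^{-3}.
\end{equation}
By \eqref{eq:sep}, the points $\bar y$ have mutual distances greater than $1/2$. Comparing volumes gives $|B_L(o)|\leq(4L+1)^N\leq L^{2N}$.

The next theorem turns this geometric information into combinatorial information.

\begin{theorem}\label{thm:distinguish}
There are $o,z\in V$ such that $y\mapsto\col(z,y)$ is injective on $B_L(o)$.
\end{theorem}

\begin{proof}
If $\col(z,y)=\col(z,y')$ with $y\neq y'$, then $u_z$ lies on the hyperplane bisecting $u_y$ and $u_{y'}$. We will show that the random walk is rarely on any of these hyperplanes. For this we first find a scale at which it moves transversally to all of them.

Put $g(t)=\min_x\log\det(I+\Sigma_{t,x}/\eps)$. By Theorem~\ref{thm:dim}(ii), we have $0\leq g(t)\leq2N\log(1/\eps)$ for $t\leq\rho^{1/4}$. Remark~\ref{rem:good} gives $4N+1$ good times in $[\rho^{1/8},\rho^{1/4}]$ with successive ratios at least $L^{11N}$. Two consecutive ones, $t<T$, satisfy
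\begin{equation}\label{eq:window}
g(T)-g(t)\leq\tfrac12\log(1/\eps).
\end{equation}
Let $o$ attain the minimum in $g(T)$, and put $B=\Sigma_{T,o}+\eps$ and $J=L^{10N}$.

Call $z$ \emph{regular} if $\tr(B^{-1}\Sigma_{t,z})\leq N$. Start the walk at $o$ and let $Z=X_{it}$, with $i$ independent and uniform in $\{0,\dots,J-1\}$. Then $\EE\Sigma_{t,Z}=\Sigma_{Jt,o}$. By Proposition~\ref{prop:gradient}(ii) and Markov's inequality, $Z$ is regular with probability at least $9/10$.

Let $z$ be regular, and consider $B^{-1/2}(\Sigma_{t,z}+\eps)B^{-1/2}$. Its determinant is at least $\eps^{1/2}$ by \eqref{eq:window}. It is bounded above by $I+B^{-1/2}\Sigma_{t,z}B^{-1/2}$, so the product of all its eigenvalues except the smallest is at most $e^N$. Therefore,
\begin{equation}\label{eq:lower}
\Sigma_{t,z}+\eps\geq e^{-N}\eps^{1/2}B.
\end{equation}

Fix distinct $y,y'\in B_L(o)$, and put $w=u_y-u_{y'}$ and $\xi=w/|w|$. The vector $w$ is a sum of at most $2L$ edge vectors of $B_L(o)$. So Proposition~\ref{prop:gradient}(i) gives $\ip{B^{-1}w}w\leq NL^2$. Since $1\leq\ip\xi w^2\leq\ip{B\xi}\xi\ip{B^{-1}w}w$, we infer from \eqref{eq:lower} that
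\[
\ip{\Sigma_{t,z}\xi}\xi\geq e^{-N}N^{-1}L^{-7}-\eps\geq\eps\quad\text{for all regular }z.
\]
Let $F(x)=\ip\xi{u_x}$. By H\"older's inequality, $\EE|M_t|\geq(\EE M_t^2)^{3/2}(\EE M_t^4)^{-1/2}$. Together with \eqref{eq:mart} and $t\geq\rho^{1/8}$, this yields
\[
\EE_z|F(X_t)|\geq c\,\eps^{3/2}\sqrt t\quad\text{if $z$ is regular and }F(z)=0.
\]
The process $Y_j=(1-\lambda)^{-j}F(X_j)$ is a martingale, so $|Y_j|$ is a submartingale. Summing its expected increments over the $J$ blocks of length $t$ gives
\[
J\,\mathbb P\big(Z\text{ is regular},\,F(Z)=0\big)\,c\,\eps^{3/2}\sqrt t\leq\EE_o|Y_{Jt}|\leq C\sqrt{Jt}.
\]
In the last step, we used \eqref{eq:mart} and $|F(o)|\leq2L$, which holds because $F(y)=|w|/2$.

The probability on the left is thus at most $CL^{15-5N}$. There are at most $L^{4N}$ pairs $y,y'$. Hence some regular $z$ satisfies $\ip{u_z}{u_y}\neq\ip{u_z}{u_{y'}}$ for all of them, as required.
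\end{proof}

\section{Frames and translations}

We keep $o,z$ from Theorem~\ref{thm:distinguish} and write $B_r=B_r(o)$.

\begin{definition}
An \emph{$r$-frame} is a map $f\colon B_r\to V$ with $\col(f(y),f(y'))=\col(y,y')$ for all $y,y'\in B_r$. We denote the set of $r$-frames by $\cF_r$ and put $\pi(f)=f(o)$.
\end{definition}

An $r$-frame is a bijection onto $B_r(\pi(f))$. It induces a linear isometry $u_y\mapsto u_{f(y)}$ on the span of the $u_y$ with $y\in B_r$. The $r$-frames with $\pi(f)=o$ form a group $K_r$.

\begin{proposition}\label{prop:frames}\leavevmode
\begin{enumerate}[(i)]
\item Let $r\leq L/3$, $y\in B_r$, and $\col(o',y')=\col(o,y)$. Then some $r$-frame maps $o$ to $o'$ and $y$ to $y'$.
\item There is an integer $r$ with $\sqrt L\leq r\leq L/3$ such that every $(r-1)$-frame extends to a unique $r$-frame. Moreover, an $r$-frame is determined by its values at $o$ and at a fixed set of at most $2N$ points of $B_{2r/3}$.
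\end{enumerate}
\end{proposition}

\begin{proof}
(i) By coherence, there is $z'$ with $\col(z',o')=\col(z,o)$ and $\col(z',y')=\col(z,y)$. By coherence and Theorem~\ref{thm:distinguish}, for each $x\in B_L$ there is exactly one point $f(x)$ with
\[
\col(z',f(x))=\col(z,x),\qquad\col(o',f(x))=\col(o,x).
\]
The map $f\colon B_L\to B_L(o')$ is injective, hence bijective. So $\col(z',\cdot)$ is injective on $B_L(o')$. Also, $f(o)=o'$ and $f(y)=y'$.

Let $x_1,x_2\in B_r$. Coherence gives a point $x'$ with $\col(z',x')=\col(z,x_2)$ and $\col(f(x_1),x')=\col(x_1,x_2)$. It lies in $B_{3r}(o')$, so it equals $f(x_2)$. Thus $f$ preserves colors on $B_r$.

(ii) Let the depth of an edge be the larger of the distances of its endpoints from $o$. We select edges of $B_L$ one after another. At each step, we take an edge of least depth whose vector has distance more than $1/3$ from the span of the vectors already selected. At most $N$ edges are selected. Otherwise, the first $N+1$ vectors would span a parallelepiped of volume at least $3^{-N-1}$, while Theorem~\ref{thm:dim}(i) bounds this volume by $(N+1)L^{-4}$.

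Hence there is $R=2^j\lceil\sqrt L\rceil$, with $1\leq j\leq N+1$, such that no selected edge has depth in $(R/2,R]$. Every edge vector of $B_R$ then lies within $1/3$ of the span of the selected vectors of depth at most $R/2$.

Let $R/2\leq r\leq R$. Suppose that two $r$-frames agree at $o$ and at the endpoints of these selected edges. Their images of any edge vector of $B_r$ differ by at most $2/3$. By \eqref{eq:sep} and induction along paths from $o$, the two frames are equal.

It follows that the restriction maps $\cF_r\to\cF_{r-1}$ and $K_r\to K_{r-1}$ are injective for $R/2<r\leq R$, and that $|K_{R/2}|\leq n^{2N}$. A proper subgroup has index at least two, and $2N\log_2n<R/4-1$. So $|K_r|=|K_{r-1}|$ for some $r\in(3R/4,R]$. By (i), we have $|\cF_r|=n|K_r|$, and this $r$ has the required properties.
\end{proof}

Fix this $r$, put $\cF=\cF_r$, and let $f_0\in\cF$ be the inclusion map. Let $\cS=\{s\in\cF:\pi(s)\in B_1\}$. For $f\in\cF$ and $s\in\cS$, let $fs\in\cF$ be the extension of the $(r-1)$-frame $f\circ s$. The map $f\mapsto fs$ is a permutation of $\cF$, whose inverse is obtained in the same way from $f\circ s^{-1}$. Let $G$ be the group generated by these permutations, acting on the right.

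A word $w$ of length $j\leq r$ in the letters $s^{\pm1}$, $s\in\cS$, defines an element of $G$. By composition, it also defines a map on $B_{r-j}$, and
\begin{equation}\label{eq:word}
(fw)(y)=f(w(y))\qquad(f\in\cF,\ y\in B_{r-j}).
\end{equation}
We record three consequences.
\begin{enumerate}[(F1)]
\item The color of $(\pi(f),\pi(fw))$ is $\col(o,w(o))$, independently of $f$.
\item If $j\leq r/3$ and $w$ fixes $B_{2r/3}$ pointwise, then $w=1$ in $G$.
\item Every point of $B_r$ equals $w(o)$ for a word $w$ of length at most $r$, and $\pi(f_0G)=V$.
\end{enumerate}
For (F3), follow a path from $o$ and use that every neighbor of $o$ is $s(o)$ for some $s\in\cS$.

\begin{proposition}\label{prop:abelian}
There is a non-empty set $\mathcal T\subset G\setminus\{1\}$ of pairwise commuting elements which is closed under conjugation and inversion. It has at most $L^{1/50}$ elements, each given by a word of length at most $L^{1/7}$.
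\end{proposition}

\begin{proof}
We first approximate each $s\in\cS$ by an affine isometry of $W$. For $y\in B_r$, put $a_y=\bar y$ and $b_y=\overline{s(y)}-\overline{s(o)}$. By \eqref{eq:proj}, corresponding inner products of these two families differ by at most $\eta=5L^{-6}$.

Choose $a_{y_1},\dots,a_{y_m}$ to be a basis of maximal volume for the span of the $a_y$. Then $a_y=\sum c_ia_{y_i}$ with $|c_i|\leq1$, and hence $|b_y-\sum c_ib_{y_i}|^2\leq(N+1)^2\eta$. The Gram matrices of $(a_{y_i})$ and $(b_{y_i})$ differ by at most $N\eta$ in operator norm, so their square roots differ by at most $\sqrt{N\eta}$. Polar decomposition gives an orthogonal map $O_s$ of $W$ with $|O_sa_{y_i}-b_{y_i}|\leq\sqrt{N\eta}$ for all $i$. Therefore $\alpha_s(\xi)=O_s\xi+\overline{s(o)}$ satisfies
\[
|\alpha_s(\bar y)-\overline{s(y)}|\leq L^{-2}\qquad(y\in B_r).
\]
Extend $s\mapsto\alpha_s$ to a homomorphism $w\mapsto\alpha_w$ on the free group over $\cS$, and let $O_w$ be the linear part of $\alpha_w$. If $w$ has length $j\leq r/3$, then $|\alpha_w(\bar y)-\overline{w(y)}|\leq jL^{-2}$ on $B_{2r/3}$. Since the points $\bar y$ are $1/2$-separated, (F2) shows for such words that
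\begin{equation}\label{eq:trivial}
\sup_{|\xi|\leq L}|\alpha_w(\xi)-\xi|\leq\tfrac14\quad\Longrightarrow\quad w=1\text{ in }G.
\end{equation}

Put $\beta=2^{-22}$. There is an integer $M\leq\exp(CN^2)$ such that, among any $M$ orthogonal maps of $W$, two are within $\beta$ in operator norm. As $\kappa$ is large, $M\leq L^{1/100}$. Let $G_j\leq G$ be generated by the words $w$ of length at most $j$ with $\|O_w-I\|\leq\beta$.

The index of $G_{2M}$ is less than $M$. Otherwise, $M$ distinct right cosets would have representatives of length less than $M$, and two of these would satisfy $w_1w_2^{-1}\in G_{2M}$. Consequently, $G_j=G_{j+2}$ for some $j$ with $2M\leq j\leq4M$. This subgroup $G_j$ is normal, because conjugation preserves $\|O_w-I\|$. It is non-trivial, since $|G|\geq n>M$.

For an affine isometry $\alpha$ with linear part $O$, put $\|\alpha\|=\|O-I\|+\beta|\alpha(0)|/(4M)$. Let $\alpha'$ be a second one, with linear part $O'$. The identities
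\begin{align*}
OO'-O'O&=(O-I)(O'-I)-(O'-I)(O-I),\\
\alpha\alpha'(0)-\alpha'\alpha(0)&=(O-I)\alpha'(0)-(O'-I)\alpha(0)
\end{align*}
give $\|[\alpha,\alpha']\|\leq2\|\alpha\|\|\alpha'\|$.

The generating words of $G_j$ satisfy $\|\alpha_w\|\leq2\beta$. Put $q=\lceil\frac1{10}\log_2L\rceil$. A left-normed commutator $w$ of $q$ generating words has $\|\alpha_w\|\leq(4\beta)^q\leq L^{-2}$, and its length is at most $2^{q+1}\cdot4M\leq L^{1/8}$. By \eqref{eq:trivial}, it is trivial in $G$.

Now take a left-normed commutator of generating words which is non-trivial in $G$ and has the largest possible weight. It is central in $G_j$. Its conjugates in $G$ are therefore central in $G_j$ as well. There are fewer than $M$ of them, and they are given by words of length at most $L^{1/8}+2M$. Let $\mathcal T$ consist of these conjugates and their inverses.
\end{proof}

So far, the abelian group $\Lambda=\langle\mathcal T\rangle$ acts only on frames. We now pass to $V$. The main point is to show that if a long word closes up at one frame, then it closes up at all frames. We obtain this by extrapolating from short words.

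\begin{theorem}\label{thm:translations}
The set $V$ carries the structure of an abelian group with zero $o$, and has a generating set $X_0=-X_0\subset B_{L^{1/7}}$, such that the following holds. If $w$ is a sum of $j\leq L^{1/3}$ elements of $X_0$, then $w\in B_L$ and the basis relation $\col(0,w)$ is translation invariant. Moreover, every $w'$ with $\col(0,w')=\col(0,w)$ is a sum of $j$ elements of $X_0$.
\end{theorem}

\begin{proof}
For a frame $f$ with $\pi(f)=x$, put
\[
Q(x,y)=\frac{|\{\tau\in\mathcal T:\pi(f\tau)=y\}|}{|\mathcal T|}.
\]
The frames at $x$ are the $fk$ with $k\in K_r$, and $\pi(fk\tau)=\pi(fk\tau k^{-1})$. So $Q$ does not depend on the choice of $f$. It is stochastic, and it is symmetric because $\mathcal T=\mathcal T^{-1}$. By \eqref{eq:word} and Proposition~\ref{prop:frames}(i), it belongs to $\cA$.

If $Q=I$, then $\pi(f\tau g)=\pi(fg\cdot g^{-1}\tau g)=\pi(fg)$ for all $f\in\cF$, $\tau\in\mathcal T$ and $g\in G$. By \eqref{eq:word} and (F3), this forces $f\tau=f$, contrary to $\tau\neq1$. Hence Proposition~\ref{prop:embedding} applies to $(I+Q)/2$. Let $\lambda'$ be its spectral gap, $\phi'_x$ the associated unit vectors, and $D\leq3\lambda'^{-1/2}\log(2n)$ the diameter of its graph.

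Put $\Phi(f)=\phi'_{\pi(f)}$. The group $\Lambda$ acts unitarily on vector-valued functions on $\cF$ by $(\tau\Phi)(f)=\Phi(f\tau)$. The average of $\tau\Phi$ over $\mathcal T$ is $(1-2\lambda')\Phi$. So for every character $\chi$ of $\Lambda$ occurring in $\Phi$, the average of $|\chi(\tau)-1|^2$ over $\mathcal T$ is $4\lambda'$. In particular, $|\chi(\tau)-1|\leq\gamma:=2\sqrt{|\mathcal T|\lambda'}$ for each $\tau\in\mathcal T$. Since $|\cF|\leq n^{2N+1}$, we get
\begin{equation}\label{eq:diff}
\max_f|(\tau_1-1)\cdots(\tau_m-1)\Phi(f)|\leq\sqrt{|\cF|}\,\gamma^m\leq n^{N+1}\gamma^m\qquad(\tau_i\in\mathcal T).
\end{equation}

Let $g=\tau_1\cdots\tau_J$ with $\tau_i\in\mathcal T$ and $J\leq2D+1$, and let $m=\lceil L^{1/7}\rceil$. For $U\subset\{1,\dots,J\}$, write $\partial_U=\prod_{i\in U}(\tau_i-1)$. In the group ring of $\Lambda$, we have
\[
g=\sum_{|U|<m}\partial_U+\sum_{|U|=m}\partial_U\prod_{i>\max U}\tau_i.
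\]
Insert this into $\ip{\Phi(f)}{(g\Phi)(f)}$. The first sum involves only words of length at most $L^{2/7}$. By (F1), its contribution does not depend on $f$. By \eqref{eq:diff} and $eJ\gamma\leq CL^{1/100}\log(2n)\leq m/2$, the contribution of the second sum has absolute value at most
\[
n^{N+1}\binom Jm\gamma^m\leq n^{N+1}2^{-m}<\frac1{8n^2}.
\]
Thus, if $\pi(fg)=\pi(f)$ for one frame $f$, then $|\Phi(fg)-\Phi(f)|<1/n$ for all $f$. By Proposition~\ref{prop:embedding}(ii), the element $g$ then lies in the subgroup
\[
\Lambda_0=\{g\in\Lambda:\pi(fg)=\pi(f)\text{ for all }f\in\cF\}.
\]

Consider the map $\Lambda/\Lambda_0\to V$ given by $g\mapsto\pi(f_0g)$. Every point is the image of a product of at most $D$ elements of $\mathcal T$. We have just shown that two products, of at most $D+1$ and at most $D$ elements, are congruent modulo $\Lambda_0$ whenever they have the same image. By induction, every element of $\Lambda$ is congruent to a product of at most $D$ elements. Hence the map is bijective. We use it to make $V$ an abelian group, and let $X_0$ be the image of $\mathcal T$.

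Finally, let $w$ be the image of a product $g$ of $j\leq L^{1/3}$ elements of $\mathcal T$. Then $g$ is given by a word of length at most $L^{10/21}\leq r$. So $w=g(o)\in B_r$, and (F1) gives $\col(x,x+w)=\col(0,w)$ for all $x$.

Conversely, suppose that $\col(x,y)=\col(0,w)$. By Proposition~\ref{prop:frames}(i), there is a frame $f$ with $\pi(f)=x$ and $\pi(fg)=y$. Write $f=f_0g'k$, where $g'\in\Lambda$ represents $x$ and $k\in K_r$. Then $y=\pi(f_0g'\cdot kgk^{-1})$. So $y-x$ is also a sum of $j$ elements of $X_0$, and all translates of $(x,y)$ have the same color.
\end{proof}

\section{Schur rings and affine groups}

The translation invariant matrices in $\cA$ form an algebra $\cA_0$, which is closed under transposition and entrywise products. It defines a partition of $V$ into \emph{basic sets} $[w]$, with $[0]=\{0\}$, such that the functions constant on basic sets are closed under convolution. In other words, $\cA_0$ is a Schur ring over $V$. By construction,
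\begin{equation}\label{eq:coarse}
\col(x,y)=\col(x',y')\quad\Longrightarrow\quad[y-x]=[y'-x'].
\end{equation}
Sums and differences of basic sets are unions of basic sets. By primitivity, every non-zero basic set generates $V$.

We use Schur's multiplier theorems \cite[Theorem 23.9]{Wielandt}. For a basic set $X$ of a Schur ring over an abelian group $V$ of order $n$, they state the following.
\begin{enumerate}[(S1)]
\item If $m$ is coprime to $n$, then $mX=\{mx:x\in X\}$ is a basic set.
\item Let $p$ be a prime dividing $n$, and let $V[p]=\{x:px=0\}$. The elements $px$, where $x\in X$ and $p\nmid|X\cap(x+V[p])|$, form a union of basic sets.
\end{enumerate}

\begin{proposition}\label{prop:vector}
We have $V\cong\FF_p^d$, with $p\geq\sqrt\rho$ prime and $d\leq N$. There is a non-zero basic set $X$ with $|X|\leq k:=7^N$ whose elements are sums of at most $L^{1/7}$ elements of $X_0$.
\end{proposition}

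\begin{proof}
Start with $w_0\in X_0\setminus\{0\}$. Given $w_i$, put $l_i=|u_{w_i}-u_o|$. If there are distinct $w,w'\in[w_i]$ with $|u_w-u_{w'}|\leq l_i/2$, put $w_{i+1}=w-w'$. By Theorem~\ref{thm:translations} and induction, the elements of $[w_i]$ are sums of $2^i$ elements of $X_0$, and $1\leq l_i\leq2^{-i}L^{1/7}$. So the process stops with $2^i\leq L^{1/7}$. Let $X=[w_i]$. By \eqref{eq:proj}, the points $\bar w$ with $w\in X$ have norm at most $l_i$ and mutual distances greater than $l_i/3$. Hence $|X|\leq7^N$.

A step of the Cayley graph of $X\cup-X$ moves $u$ by at most $L$. Since $\sum_xu_x=0$, this graph has diameter at least $\rho/L$.

Let $p$ be a prime dividing $n$. The set in (S2) lies in the proper subgroup $pV$, so it is contained in $\{0\}$. Suppose that $pX\neq\{0\}$. Then some coset of $V[p]$ meets $X$ in at least $p$ points. Hence $p\leq k$, and some basic set $Y\subset X-X$ contains an element of order $p$.

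By (S1), we have $mY=Y$ for all units $m$ modulo $n$ with $m\equiv1\pmod p$. These units form a subgroup of index $p-1$. So if $y\in Y$ has order $q$, Euler's function satisfies $\varphi(q)\leq(p-1)|Y|\leq k^3$, which gives $q\leq2k^6$. Since $Y$ generates $V$, the diameter above is at most $4k^8<\rho/L$. This is a contradiction.

Thus $pX=\{0\}$ and $V\cong\FF_p^d$. As $X$ contains a basis, we have $dp\geq\rho/L$. This gives $p\geq\sqrt\rho$ and $d=\log n/\log p\leq N$.
\end{proof}

Fix a basis $b_1,\dots,b_d$ contained in $X$. Let $\mathcal L$ be the set of linear maps sending every $b_i$ into $X$. Let $H\subset\mathcal L$ be the group of linear maps that preserve every basic set. Then $|H|\leq|\mathcal L|\leq k^d$.

\begin{proposition}\label{prop:orbits}
The basic sets are the orbits of $H$.
\end{proposition}

\begin{proof}
Let $\zeta=e^{2\pi i/p}$. Call two linear functionals $\ell,\ell'$ equivalent if $\sum_{y\in Y}\zeta^{\ell(y)}=\sum_{y\in Y}\zeta^{\ell'(y)}$ for every basic set $Y$. As $p$ is prime, this means that $\ell$ and $\ell'$ take the same multiset of values on each $Y$. Considering $Y=X$, we see that every class has at most $k^d$ elements.

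The Fourier transforms of the functions constant on basic sets form a unital algebra under pointwise multiplication. They are therefore exactly the functions constant on classes. So for a non-zero class $\Omega$, the function $w\mapsto\sum_{\ell\in\Omega}\zeta^{\ell(w)}$ is constant on basic sets. In particular, the annihilator of $\Omega$ is a proper subgroup and a union of basic sets. Hence it is zero, and $\Omega$ spans the dual space. The counting argument above, applied to $\Omega$, shows that every basic set has at most $k_0:=k^{d^2}$ elements.

For each $h\in\mathcal L\setminus H$, choose $y_h=\sum c_ib_i$ with $hy_h\notin[y_h]$, and put
\[
Y_h=[y_h]\cup(c_1X+\dots+c_dX).
\]
By (S1), this is a union of basic sets. It contains $hy_h$ and has at most $2k_0$ elements. Call $\ell$ \emph{generic} if it is injective on $X$ and on every $Y_h$. The proportion of non-generic functionals is at most $2k_0^3/p$.

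Let $\ell$ be generic and let $\ell'$ be equivalent to it. Then $\ell'$ is generic too. Define $h\in\mathcal L$ by $\ell'(hb_i)=\ell(b_i)$, so that $\ell'\circ h=\ell$. If $h\notin H$, then $\ell'(hy_h)=\ell(y_h)\in\ell'([y_h])$. Injectivity of $\ell'$ on $Y_h$ gives $hy_h\in[y_h]$, a contradiction. Thus the class of a generic functional lies in one $H$-orbit.

Given $w\in V$, consider
\[
\psi=\frac{1_{Hw}}{|Hw|}-\frac{1_{[w]}}{|[w]|}.
\]
This function is $H$-invariant and orthogonal to all functions constant on basic sets. So $\widehat\psi$ is $H$-invariant and sums to zero over each class. It therefore vanishes at all generic functionals. Since $\log k_0\leq N^3\log7$ and $p\geq\sqrt\rho$, we obtain
\[
|\operatorname{supp}\psi|\cdot|\operatorname{supp}\widehat\psi|\leq2k_0^4\,n/p<n.
\]
For a non-zero function on an abelian group of order $n$, this product is at least $n$ by the uncertainty principle; see, e.g., \cite{Tao}. Hence $\psi=0$ and $[w]=Hw$.
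\end{proof}

It remains to show that every basis relation is translation invariant.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $w\in V$. We first choose $v=\sum a_ib_i$, with integers $0\leq a_i\leq|H|^3$, such that the vectors $v+w'$ with $w'\in Hw$ lie in distinct $H$-orbits. An equation $v+w'=h(v+w'')$ with $w'\neq w''$ forces $h\neq1$, so it confines $v$ to a proper affine subspace. Such a subspace contains at most a fraction $1/(|H|^3+1)$ of the candidates, and there are at most $|H|^3$ equations. Hence $v$ exists.

The vector $v$ is a sum of at most $N\,7^{3N^2}L^{1/7}\leq L^{1/3}$ elements of $X_0$, because $\kappa$ is large. By Theorem~\ref{thm:translations}, we have $\col(x-v,x)=\col(-v,0)$ for every $x\in V$. By coherence, there is $y$ with
\[
\col(x,y)=\col(0,w),\qquad\col(x-v,y)=\col(-v,w).
\]
By \eqref{eq:coarse} and Proposition~\ref{prop:orbits}, the vector $w'=y-x$ satisfies $w'\in Hw$ and $v+w'\in H(v+w)$. The choice of $v$ gives $w'=w$. Thus $\col(x,x+w)=\col(0,w)$ for all $x$ and $w$, that is, $\cA=\cA_0$. So the basis relations are the orbitals of $V\rtimes H$, and $H$ is irreducible by primitivity.

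An automorphism of $\fX$ acts on $\cF$ by composition, and this action commutes with $G$. By (F3), an automorphism fixing $f_0$ is trivial. So the stabilizer of $o$ in $\Aut(\fX)$ embeds into $K_r$. By Proposition~\ref{prop:frames}(ii) and \eqref{eq:rho}, its order is at most $|B_L|^{2N}\leq L^{4N^2}<p$. The translations therefore form a Sylow $p$-subgroup of index less than $p$, which is normal by Sylow's theorem. Hence the stabilizer acts linearly and equals $H$.
\end{proof}

We conclude with two cases in which there are no exceptions.

\begin{corollary}
The bound $\exp(C_*(\log n)^{4/5})$ holds for the diameter of
\begin{enumerate}[(i)]
\item every constituent graph of a primitive coherent configuration whose number of points $n$ is not a prime power;
\item every non-diagonal undirected orbital graph of a primitive permutation group of degree $n$ which is not of affine type.
\end{enumerate}
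\end{corollary}

\begin{proof}
Part (i) is immediate from Theorem~\ref{thm:main}. If the bound fails in (ii), the theorem applied to the orbitals shows that the group is contained in $\FF_p^d\rtimes H$. By the proof above, the translations form the unique Sylow $p$-subgroup of $\FF_p^d\rtimes H$. A transitive subgroup has order divisible by $p^d$, so it contains all translations and is of affine type.
\end{proof}

\end{document}
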